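\documentclass[12pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\var}{\varepsilon}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Removing singularities under a regular surface for the free boundary Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove blow-up criteria for the free boundary Euler equations, without surface tension, that involve only the shape of the surface. If a smooth irrotational drop in $\R^d$, $d=2,3$, breaks down at time $T$, then the curvature of its surface becomes unbounded or the surface approaches itself. More precisely, the smaller of the two corresponding lengths cannot stay above $c(T-t)^\sigma$ for any $\sigma<2/(d+2)$. The same holds for rotational flows under the Beale--Kato--Majda and Taylor conditions. Gravity waves on deep water stay smooth as long as their slope and curvature are controlled. This answers a question of Craig and Wayne.

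\noindent{\bf keywords:} water waves, free boundary Euler equations, geometric blow-up criterion, blow-up rate
\end{abstract}

\section{Introduction}

An ideal fluid filling a moving domain $\Omega_t\subset\R^d$, $d\in\{2,3\}$, with free surface $\Gamma_t=\partial\Omega_t$, obeys
\begin{equation}\label{euler}
\begin{cases}
\partial_tu+(u\cdot\nabla)u+\nabla p=-ge_d,\quad \nabla\cdot u=0&\text{in }\Omega_t,\\
p=0,\quad \Gamma_t\text{ moves with the velocity }u&\text{on }\Gamma_t.
\end{cases}
\end{equation}
Here $p$ is the pressure and $g\ge0$ is the gravity. We write $\omega=\nabla u-(\nabla u)^T$ for the vorticity, $n$ for the outer unit normal, and $a=-n\cdot\nabla p$ for the Taylor coefficient. We treat two geometries.
\begin{itemize}
\item[(D)] \emph{A drop.} The domain is bounded and connected. A solution is smooth on $[0,T)$ if its flow map $X$ is smooth on $[0,T)\times\overline{\Omega_0}$ and each $X(t,\cdot)$ is an embedding.
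\item[(W)] \emph{Gravity waves on deep water.} Here $\Omega_t=\{x_d<\eta(t,x')\}$, $g>0$, $\omega=0$, and $u$ and $\nabla(p+gx_d)$ belong to $L^2(\Omega_t)$. A solution is smooth if $\eta$ and the trace of the velocity potential lie in $C([0,T);H^s(\R^{d-1}))$ for every $s$.
\end{itemize}
Under the Taylor condition $a\ge c>0$ the problem is locally well posed \cite{wu1,wu2,lin,cs1}. For irrotational waves this condition follows at each fixed time from the maximum principle \cite{wu2}. Smooth solutions can overturn \cite{turn} and can end in a splash, where the surface touches itself \cite{splash,cs2}.

Without a boundary, breakdown is governed by the criterion of Beale, Kato and Majda \cite{bkm}. Craig and Wayne \cite{cw} asked how water waves break down, and in particular whether breakdown can be attributed to a geometric event such as the divergence of the curvature. Wang and Zhang \cite{wz} proved in case (W) that the solution continues if the mean curvature $\mathcal H$ satisfies
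\begin{equation}\label{wzc}
\sup_{t<T}\|\mathcal H\|_{L^2\cap L^q}+\int_0^T\|\nabla_{x'}(u|_{\Gamma_t})\|_{L^\infty}^6\,dt<\infty,\qquad \inf a>0,
\end{equation}
for some $q>2(d-1)$. Further criteria are due to de Poyferr\'e \cite{poy}, to Wang, Zhang, Zhao and Zheng \cite{wzzz}, and to Ginsberg \cite{gin}. The sharpest one known to us is that of Ifrim, Pineau, Tataru and Taylor \cite{iptt}. Besides the Taylor condition and the absence of self-contact, it asks for
\begin{equation}\label{ipttc}
\sup_{t<T}\big(\|u\|_{C^{\frac12+\var}}+\|\Gamma_t\|_{C^{1,\var}}\big)
+\int_0^T\big(\|u\|_{W^{1,\infty}}+\|\Gamma_t\|_{C^{1,\frac12}}\big)dt<\infty .
\end{equation}
Each of these criteria assumes a bound on the velocity gradient, at least on the surface. They leave open the possibility that the velocity becomes singular at a surface which itself stays smooth. Our aim is to exclude this, and also to exclude singularities in which the surface degenerates too slowly.

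We measure the regularity of a domain by a length. Let $0<\alpha\le1$ and $r>0$. We write $\Omega\in\cR_\alpha(r)$ if for each $z\in\partial\Omega$, in Cartesian coordinates with origin $z$ and $e_d=n(z)$,
\[
\Omega\cap B(z,r)=\{x\in B(z,r):x_d<\phi(x')\},
\]
where $\phi$ is defined for $|x'|<r$, $\phi(0)=0$, $\nabla\phi(0)=0$, and $|\nabla\phi(x')-\nabla\phi(y')|\le r^{-\alpha}|x'-y'|^\alpha$. Clearly $\cR_\alpha(r)\subset\cR_\alpha(r')$ for $r'\le r$, and $\cR_\alpha(r)\subset\cR_{\alpha'}(r/2)$ for $\alpha'\le\alpha$. Our main result reads as follows.

\begin{thm}\label{thm1}
Consider a smooth solution of \eqref{euler} in case {\rm(D)} on $[0,T)$, $T<\infty$. Suppose that
\begin{equation}\label{geo}
\Omega_t\in\cR_\alpha\big(c_0(T-t)^\sigma\big)\qquad\text{for all }t\in[0,T)
\end{equation}
for some $\frac12<\alpha\le1$, $c_0>0$ and $0\le\sigma<\frac2{d+2}$. If $\omega\not\equiv0$, suppose also that
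\begin{equation}\label{rot}
\int_0^T\|\omega(t)\|_{L^\infty}\,dt<\infty,\qquad \inf_{t<T}\,\min_{\Gamma_t}a>0 .
\end{equation}
Then the solution extends smoothly beyond $T$.
\end{thm}

Let $\kappa(t)$ be the largest absolute value of a principal curvature of $\Gamma_t$. Let $\delta(t)$ be the length of the shortest chord that meets $\Gamma_t$ orthogonally at both ends. Theorem \ref{thm1} gives a lower bound for the blow-up rate of these quantities.

\begin{thm}\label{thm2}
Consider a smooth solution in case {\rm(D)} which is irrotational or satisfies \eqref{rot}. If it does not extend beyond $T<\infty$, then
\[
\limsup_{t\to T}\,(T-t)^\sigma\Big(\kappa(t)+\frac1{\delta(t)}\Big)=\infty
\qquad\text{for every }\sigma<\frac2{d+2}.
\]
\end{thm}

\begin{rem}
For $d=2$ the vorticity is transported, so the first condition in \eqref{rot} always holds. The term $1/\delta$ cannot be omitted, because the curvature stays bounded in a splash \cite{splash,cs2}.
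\end{rem}

\begin{rem}
Condition \eqref{geo} asks more of the surface than \eqref{ipttc} does. In exchange, both conditions on the velocity disappear, and for irrotational flows so does the Taylor condition. The exponent $2/(d+2)$ comes from the scaling that preserves the kinetic energy. We do not know whether $\sigma=2/(d+2)$ or $\alpha=1/2$ is admissible.
\end{rem}

The form of our criteria is suggested by the work of Chae and Wolf \cite{chw} on axisymmetric flows. They reduce the flow off the axis to a Boussinesq system and put the main hypothesis on the transported temperature. Two integrations in time along particle paths convert it into control of the vorticity. The remaining norm of the velocity is removed by interpolation with the kinetic energy, and a whole range of blow-up rates is excluded.

A fluid with a free boundary is a stratified fluid whose transported density is the indicator function of $\Omega_t$, so a criterion of the same kind makes sense here. The new difficulty is that the shape of the surface does not bound the acceleration, which is quadratic in the unknown Lipschitz norm $K$ of $u$. We overcome it with the mechanism of Landau's inequality $\|f'\|^2\le C\|f\|\|f''\|$, applied in time to three nearby surface particles. Their deviation from a plane is bounded by the geometry, and their relative acceleration is $O(K^2)$. This bounds the normal velocity in $C^{\alpha+1/2}$ by $CK$. As $\alpha+\frac12>1$, interpolation with the energy then bounds $K$.

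The same argument applies to the classical water wave problem.

\begin{thm}\label{thm3}
Consider a smooth solution of \eqref{euler} in case {\rm(W)} on $[0,T)$, $T<\infty$. If
\begin{equation}\label{ww}
\sup_{t<T}\big(\|\nabla\eta(t)\|_{L^\infty}+\|\mathcal H(t)\|_{L^2\cap L^q}\big)<\infty
\end{equation}
for some $q>2(d-1)$, then the solution extends smoothly beyond $T$.
\end{thm}

\begin{rem}
Thus the conditions on the velocity and on $a$ in \eqref{wzc} can be replaced by a bound on the slope. That bound is needed for the surface to remain a smooth graph \cite{turn}.
\end{rem}

The paper is arranged as follows. Section 2 contains the basic estimate, Theorem \ref{thmV}, which bounds the velocity in terms of the surface. In Section 3 we use it to verify \eqref{ipttc} and prove Theorems \ref{thm1} and \ref{thm2}. In Section 4 we verify \eqref{wzc} and prove Theorem \ref{thm3}. Appendix A contains a H\"older estimate for the pressure. Appendix B states the two continuation theorems and the boundary point lemma that we quote.

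\medskip
{\em For $0<\beta\le1$ we write $[f]_\beta=\sup|f(x)-f(y)|/|x-y|^\beta$, the supremum being over all pairs of distinct points of the fluid domain. In particular $[u]_1$ is the Lipschitz constant. Matrices carry the operator norm.}

\section{Velocity estimate under a regular free surface}

In this section we show that regularity passes from the surface to the velocity. Both geometries are allowed, and the sign of $a$ plays no role. We fix
\[
0<\gamma<\tfrac12,\qquad \alpha=\tfrac12+\gamma .
\]

\begin{thm}\label{thmV}
Let $0<r\le1$, $\Lambda=r^{-(d+2)/2}$, $K\ge\Lambda$ and $\cE>0$. Suppose that a smooth solution satisfies, for all $t\in[t_0-1/K,t_0]$,
\begin{equation}\label{hyp}
\begin{gathered}
\Omega_t\in\cR_\alpha(r),\qquad [u]_1\le K,\qquad \|u\|_{L^2}\le\cE,\\
\sup_x\|\nabla p\|_{L^2(\Omega_t\cap B(x,r))}\le\cE K .
\end{gathered}
\end{equation}
Then at time $t_0$
\begin{align}
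[u]_1&\le\frac K8+C\Lambda+C\|\omega\|_{L^\infty}\log\big(e+r^\gamma[\omega]_\gamma\big),\label{lip}\\
r^\gamma[\nabla u]_\gamma&\le C\big(K+r^\gamma[\omega]_\gamma\big),\label{hol}
\end{align}
where $C$ depends only on $d$, $\gamma$ and $\cE$.
\end{thm}

We use three elementary properties of a domain $\Omega\in\cR_\alpha(1)$ with boundary $\Gamma$. The constants depend only on $d$.
\begin{itemize}
\item[(G1)] $|(y-z)\cdot n(z)|\le|y-z|^{1+\alpha}$ for $y,z\in\Gamma$ with $|y-z|<1$.
\item[(G2)] For $x\in\overline\Omega$ and $0<\rho\le1$, the set $\Omega\cap B(x,\rho)$ contains a ball of radius $c\rho$.
\item[(G3)] Points $x,y\in\overline\Omega$ with $|x-y|\le c$ are joined in $\overline\Omega$ by a path of length at most $C|x-y|$.
\end{itemize}

The proof of Theorem \ref{thmV} rests on two lemmas. The first contains all the dynamics.

\begin{lem}\label{lemP}
Let $K\ge1$. Suppose that for all $t\in[t_0-1/K,t_0]$
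\[
\Omega_t\in\cR_\alpha(1),\qquad [u]_1\le K,\qquad [\nabla p]_\alpha\le C_0K^2 .
\]
Then there is $C_1$, depending only on $C_0$, such that the following holds at time $t_0$. If $z\in\Gamma$, $0<\rho\le\frac1{10}$, $y_0,y_+,y_-\in\Gamma\cap B(z,\rho)$, and $y_++y_--2y_0$ is parallel to $n(z)$, then
\begin{equation}\label{bc}
\big|n(z)\cdot\big(u(y_+)+u(y_-)-2u(y_0)\big)\big|\le C_1K\rho^{1+\gamma}.
\end{equation}
\end{lem}

\begin{proof}
Let $z(t),y_0(t),y_\pm(t)$ be the particles that occupy the four points at time $t_0$. They stay on $\Gamma_t$, and on $[t_0-1/K,t_0]$ their distances change by a factor of at most $e$. Let $\nu(t)$ be the outer normal at $z(t)$. Its derivative is the tangential part of $-(\nabla u)^T\nu$, so $|\nu'|\le K$. Put
\[
\xi(t)=y_+(t)+y_-(t)-2y_0(t).
\]
The coefficients in $\xi$ add up to zero. Hence (G1) gives
\[
|\xi(t)\cdot\nu(t)|\le C\rho^{1+\alpha}.
\]
Since $\xi(t_0)$ is parallel to $\nu(t_0)$, we also have $|\xi(t_0)|\le C\rho^{1+\alpha}$. The acceleration of a particle is $-\nabla p-ge_d$, and gravity cancels in $\xi''$. Therefore
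\[
|\xi'|\le CK\rho,\qquad |\xi''|\le CK^2\rho^\alpha .
\]
Take $\theta=\rho^{1/2}/K$. By Taylor's formula,
\[
\theta\,\xi'(t_0)=\xi(t_0)-\xi(t_0-\theta)+O(\theta^2K^2\rho^\alpha),
\]
and $\theta^2K^2\rho^\alpha=\rho^{1+\alpha}$. Taking the scalar product with $\nu(t_0-\theta)$, we find
\[
|\xi'(t_0)\cdot\nu(t_0-\theta)|\le C\rho^{1+\alpha}/\theta=CK\rho^{1+\gamma}.
\]
Replacing $\nu(t_0-\theta)$ by $\nu(t_0)$ costs at most $CK\rho\cdot K\theta=CK\rho^{3/2}$. This proves \eqref{bc}.
\end{proof}

The second lemma is an elliptic estimate at a fixed time. For $x\in\overline\Omega$ and $0<\rho\le1$ set
\[
E(x,\rho)=\min_{P\text{ affine}}\ \sup_{\Omega\cap B(x,\rho)}|u-P|,
\]
and let $P_{x,\rho}$ be a minimizer. By (G2), every affine map $P$ satisfies
\begin{equation}\label{aff}
\sup_{B(x,\rho)}|P|+\rho|\nabla P|\le C\rho^{-d/2}\|P\|_{L^2(\Omega\cap B(x,\rho))}.
\end{equation}
In particular, if $B(x,\rho)\subset B(y,\rho')$, then
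\begin{equation}\label{tel}
\sup_{B(x,\rho)}|P_{x,\rho}-P_{y,\rho'}|+\rho|\nabla P_{x,\rho}-\nabla P_{y,\rho'}|\le CE(y,\rho').
\end{equation}

\begin{lem}\label{lemE}
Let $\Omega\in\cR_\alpha(1)$ and $K\ge1$. Let $u$ be divergence free, with $[u]_1\le K$ and $[\nabla u]_\gamma<\infty$, and assume the property \eqref{bc}. Define
\[
m(\rho)=K\rho^\gamma+\min\big\{\|\omega\|_{L^\infty},[\omega]_\gamma\rho^\gamma\big\}.
\]
Then $E(x,\rho)\le C\rho\,m(\rho)$ for all $x\in\overline\Omega$ and $0<\rho\le1$, where $C$ depends only on $d$, $\gamma$ and $C_1$.
\end{lem}

\begin{proof}
We use the scaling method of Simon \cite{sim}. Note that
\begin{equation}\label{mm}
m(R\rho)\le\max\{1,R^\gamma\}\,m(\rho)\qquad\text{for all }R>0 .
\end{equation}
The number $S=\sup_{x,\rho}E(x,\rho)/(\rho\,m(\rho))$ is finite by (G3), since $[\nabla u]_\gamma<\infty$. Suppose the lemma is false. Then there are $\Omega_k,u_k,K_k$ as in the statement with $S_k\to\infty$. Choose $x_k,\rho_k$ at which the quotient is at least $S_k/2$. Since $E(x,\rho)\le K_k\rho$, the quotient is at most $\rho_k^{-\gamma}$, so $\rho_k\to0$. With $P_k=P_{x_k,\rho_k}$, define
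\[
w_k(y)=\frac{(u_k-P_k)(x_k+\rho_ky)}{S_k\,\rho_k\,m_k(\rho_k)},\qquad y\in D_k=\frac{\Omega_k-x_k}{\rho_k}.
\]

\emph{Step 1: compactness.} Let $E_k$ denote the quantity $E$ for $w_k$ on $D_k$. Then $E_k(0,1)\ge\frac12$, the zero map is a minimizer for $E_k(0,1)$, and by \eqref{mm}
\[
E_k(y,R)\le R\max\{1,R^\gamma\}\qquad\text{for }y\in\overline{D_k},\ 0<R\le1/\rho_k .
\]
Summing \eqref{tel} over the radii $1,2,4,\dots$ gives
\begin{equation}\label{grow}
|w_k(y)|\le C(1+|y|)^{1+\gamma}\qquad\text{for }|y|\le1/(2\rho_k).
\end{equation}
Summing it over the radii $1,\frac12,\frac14,\dots$ shows that, for $|y|\le R$, the minimizer on $B(y,s)$ has gradient at most $C_R+C\log(1/s)$. Hence on bounded sets the $w_k$ have a common modulus of continuity $C_R\,s\log(e/s)$.

Pass to a subsequence. If $\operatorname{dist}(0,\partial D_k)\to\infty$, put $D=\R^d$. Otherwise let $z_k$ be a point of $\partial\Omega_k$ nearest to $x_k$, and rotate so that $n(z_k)=e_d$. As $D_k\in\cR_\alpha(1/\rho_k)$, the domains $D_k$ converge locally to a half-space $D=\{y_d<h\}$ with $h\ge0$. In both cases $w_k$ converges locally uniformly, up to the boundary, to a continuous field $w$ on $\overline D$ that satisfies \eqref{grow}. Since $E_k(0,1)\ge\frac12$, the field $w$ is not affine.

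\emph{Step 2: the limit problem.} The divergence of $w_k$ is constant. By \eqref{mm}, the oscillation of $\nabla w_k-(\nabla w_k)^T$ on $D_k\cap B(0,R)$ is at most $C_R/S_k$. Thus $w$ has constant divergence and constant vorticity in $D$, and so it is harmonic.

Suppose that $D$ is a half-space. Fix $y_0',y_\pm'\in\R^{d-1}$ with $y_+'+y_-'=2y_0'$. Consider the three points of $\partial\Omega_k$ near $z_k$ whose tangential coordinates are $\rho_ky_0'$ and $\rho_ky_\pm'$. By \eqref{bc}, the second difference of $u_k\cdot e_d$ at these points is $O(K_k\rho_k^{1+\gamma})$. By \eqref{aff}, applied to $P_k-u_k(x_k)$, we have $|\nabla P_k|\le CK_k$. So by (G1) the second difference of $P_k$ is $O(K_k\rho_k^{1+\alpha})$. Since $m_k(\rho_k)\ge K_k\rho_k^\gamma$, the second difference of $w_k\cdot e_d$ is $O(1/S_k)$. In the limit,
\[
w_d(y_+',h)+w_d(y_-',h)=2w_d(y_0',h).
\]
Being continuous, $w_d$ is therefore affine on $\partial D$.

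\emph{Step 3: contradiction.} An entire harmonic function with the growth \eqref{grow} is affine. This settles the case $D=\R^d$. In a half-space, subtract from $w_d$ its affine boundary values and reflect oddly. It follows that $w_d$ is affine. For $i<d$ we then have $\partial_dw_i=\partial_iw_d+\text{const}$, which is a constant $c_i$. So $w_i=c_iy_d+\varphi_i(y')$, where $\varphi_i$ is harmonic on $\R^{d-1}$ and grows less than quadratically. Hence $w$ is affine, contrary to Step 1.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmV}]
Replace $u$ and $p$ by
\[
\frac1{r\Lambda}\,u\Big(t_0+\frac t\Lambda,rx\Big),\qquad \frac1{r^2\Lambda^2}\,p\Big(t_0+\frac t\Lambda,rx\Big).
\]
These solve \eqref{euler} with another value of $g$. They satisfy \eqref{hyp} with $r=1$, with $K/\Lambda$ in place of $K$, and with the same $\cE$. The new vorticity has supremum $\|\omega\|_{L^\infty}/\Lambda$ and H\"older seminorm $r^\gamma[\omega]_\gamma/\Lambda\le r^\gamma[\omega]_\gamma$. It is therefore enough to treat $r=\Lambda=1$.

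We have $|\Delta p|=|\operatorname{tr}(\nabla u)^2|\le dK^2$. Lemma \ref{lemA} and \eqref{hyp} give $[\nabla p]_\alpha\le CK^2$ on the whole time interval. So Lemmas \ref{lemP} and \ref{lemE} apply at time $t_0$.

As $\rho\to0$ we have $\nabla P_{x,\rho}\to\nabla u(x)$. Summing \eqref{tel} over dyadic radii and using \eqref{mm}, we obtain
\begin{equation}\label{dini}
|\nabla u(x)-\nabla P_{x,\rho}|+\frac{E(x,\rho)}\rho\le C\int_0^\rho m(s)\frac{ds}s .
\end{equation}
The right side is at most $C(K+[\omega]_\gamma)\rho^\gamma$. If $|x-y|=\rho\le\frac12$, compare both $\nabla u(x)$ and $\nabla u(y)$ with $\nabla P_{x,2\rho}$, using \eqref{dini} and \eqref{tel}. If $|x-y|>\frac12$, use $|\nabla u|\le K$. This proves \eqref{hol}.

To prove \eqref{lip} we bring in the energy. By \eqref{aff},
\[
|P_{x,\rho}(x)|+\rho|\nabla P_{x,\rho}|\le C\rho^{-d/2}\cE+CE(x,\rho).
\]
By (G3), $[u]_1\le C(\|u\|_{L^\infty}+\|\nabla u\|_{L^\infty})$. Together with \eqref{dini}, this gives for every $0<\rho\le1$
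\[
[u]_1\le C\rho^{-1-d/2}+CK\rho^\gamma+C\int_0^1\min\big\{\|\omega\|_{L^\infty},[\omega]_\gamma s^\gamma\big\}\frac{ds}s .
\]
Splitting the integral at $s=(e+[\omega]_\gamma)^{-1/\gamma}$ bounds it by $C+C\|\omega\|_{L^\infty}\log(e+[\omega]_\gamma)$. Choosing $\rho$ with $C\rho^\gamma\le\frac18$ yields \eqref{lip}.
\end{proof}

\section{Proof of Theorems \ref{thm1} and \ref{thm2}}

\begin{proof}[Proof of Theorem \ref{thm1}]
In a freely falling frame we have $g=0$. Then the volume, the mean $\bar u$ of $u$, and $\cE=\|u\|_{L^2}$ are conserved. If $u(0)$ is constant in space, the drop translates rigidly for all time, so we exclude this case.

After decreasing $\alpha$ and $c_0$, we may assume that $\alpha=\frac12+\gamma$ with $0<\gamma<\frac12$ and
\begin{equation}\label{exp}
\sigma\Big(\frac{d+2}2+\gamma\Big)<1 .
\end{equation}
We may also assume that $r(t)=c_0(T-t)^\sigma\le1$ and $\Lambda(t)=r(t)^{-(d+2)/2}\ge2/T$. Note that $r$ is nonincreasing. Define the continuous functions
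\begin{align*}
k(t)&=[u(t)]_1,\\
H(t)&=e+\sup_{s\le t}\big(\|\omega(s)\|_{L^\infty}+r(s)^\gamma[\omega(s)]_\gamma\big),\\
M(t)&=\Lambda(t)+\|\omega(t)\|_{L^\infty}\log H(t).
\end{align*}
Since $\partial_tu$ is divergence free and $p=0$ on $\Gamma_t$, the fields $\partial_tu$ and $\nabla p$ are orthogonal in $L^2(\Omega_t)$. Hence
\begin{equation}\label{pl2}
\|\nabla p\|_{L^2}\le\|(u\cdot\nabla)u\|_{L^2}\le\cE k .
\end{equation}
The vorticity satisfies
\begin{equation}\label{vort}
(\partial_t+u\cdot\nabla)\omega=-\omega\nabla u-(\nabla u)^T\omega .
\end{equation}
Below, $C$ may depend on the solution but not on $t$.

\medskip
\emph{Step 1: there is $N\ge1$ such that $k<NM$ on $[0,T)$.}
We first make an observation. Let $t_0\ge T/2$, and suppose that $k\le NM$ on $[0,t_0]$. For $t\le t_0$ put
\[
f(t)=\Lambda(t_0)+\|\omega(t)\|_{L^\infty}\log H(t_0),
\]
so that $f\ge M$ and $f(t_0)=M(t_0)$. By \eqref{vort}, $|f'|\le2kf\le2Nf^2$ almost everywhere, that is, $|(1/f)'|\le2N$. With
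\[
K=4NM(t_0)
\]
we conclude that $f\le2M(t_0)$, and hence $k\le K$, on $[t_0-1/K,t_0]\subset[0,t_0]$. By \eqref{geo} and \eqref{pl2}, Theorem \ref{thmV} applies with $r=r(t_0)$. It gives
\begin{equation}\label{boot}
k(t_0)\le\Big(\frac N2+C_*\Big)M(t_0),\qquad
r(t_0)^\gamma[\nabla u(t_0)]_\gamma\le C_*\big(4NM(t_0)+H(t_0)\big),
\end{equation}
where $C_*$ does not depend on $N$.

Now choose $N>2C_*$ so large that $k<NM$ on $[0,T/2]$. At a first time $t_0$ with $k=NM$, the first inequality in \eqref{boot} would be contradicted. This proves the claim, and \eqref{boot} holds for all $t_0\in[T/2,T)$.

\medskip
\emph{Step 2: the vorticity.}
Let $x(t),y(t)$ be two particles. By \eqref{vort},
\[
\frac d{dt}\frac{|\omega(x)-\omega(y)|}{|x-y|^\gamma}\le3k[\omega]_\gamma+2\|\omega\|_{L^\infty}[\nabla u]_\gamma .
\]
We integrate this inequality and use \eqref{boot}, the monotonicity of $r$, and $\|\omega\|_{L^\infty}\le\min\{H,M\}$. Adding the corresponding bound for $\|\omega\|_{L^\infty}$, we get
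\[
H(t)\le Y(t):=C+C\int_{T/2}^tMH\,ds\qquad\text{for }T/2\le t<T .
\]
Thus $(\log Y)'\le C\Lambda+C\|\omega\|_{L^\infty}\log Y$. Both $\Lambda$ and $\|\omega\|_{L^\infty}$ are integrable, so Gronwall's lemma shows that $H$ is bounded. Consequently $\omega$ is bounded and $M\le C\Lambda$. By \eqref{boot} and \eqref{exp},
\begin{equation}\label{int}
\int_0^T\big(k+[\nabla u]_\gamma\big)\,dt\le C+C\int_{T/2}^Tr^{-\gamma}\Lambda\,dt<\infty .
\end{equation}

\medskip
\emph{Step 3: the surface.}
By \eqref{int}, the flow maps $X(t,\cdot)$ are uniformly bi-Lipschitz on $\overline{\Omega_0}$. In particular the diameter of $\Omega_t$ is bounded, so $\|u\|_{L^\infty}\le|\bar u|+Ck$ and
\begin{equation}\label{B1}
\int_0^T\|u\|_{W^{1,\infty}}\,dt<\infty .
\end{equation}
From $\partial_t\nabla X=(\nabla u\circ X)\nabla X$ and \eqref{int} we see that $X(t,\cdot)$ converges in $C^{1,\gamma}(\overline{\Omega_0})$ as $t\to T$. The limit is an embedding, and we denote the image of $\Omega_0$ by $\Omega_T$. Hence there is $r_0>0$ with
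\begin{equation}\label{A1}
\Omega_t\in\cR_\gamma(r_0)\qquad\text{for all }t\in[0,T].
\end{equation}
Moreover $|n(y)-n(z)|\le C(|y-z|/r(t))^{1/2}$ for all $y,z\in\Gamma_t$. This follows from \eqref{geo} when $|y-z|<r(t)$, and it is trivial otherwise. In the charts of \eqref{A1} we therefore have
\begin{equation}\label{B2}
\int_0^T\|\Gamma_t\|_{C^{1,1/2}}\,dt\le C\int_0^Tr^{-1/2}\,dt<\infty .
\end{equation}

\medskip
\emph{Step 4: a uniform H\"older bound for the velocity.}
Let $\beta=(1+\gamma)/2$ and $A(t)=1+\sup_{s\le t}[u(s)]_\beta$. We show that $A$ is bounded.

Let $B$ be a ball of radius $s$ whose double $2B$ lies in $\Omega_t$, and let $u_B$ be the value of $u$ at its center. Apply the $L^2$ div-curl identity to a cut-off of $u-u_B$. As $\omega$ is bounded, we get
\[
\int_B|\nabla u|^2\le\frac C{s^2}\int_{2B}|u-u_B|^2+C\int_{2B}|\omega|^2\le CA^2s^{d-1+\gamma}.
\]
Cover $\Omega_t$ by Whitney balls. By \eqref{A1}, a ball of radius $\rho$ meets at most $C(\rho/s)^{d-1}$ of those with radius comparable to a given $s\le\rho$. Summing over dyadic $s$, we obtain for all $x$ and $\rho$
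\[
\int_{\Omega_t\cap B(x,\rho)}|\nabla u|^2\le CA^2\rho^{d-1+\gamma}.
\]
Also $\|u\|_{L^\infty}\le CA$, so the first inequality in \eqref{pl2} gives $\|\nabla p\|_{L^2}\le CA^2$. Lemma \ref{lemA}, used at the fixed scale $r_0$ with exponent $\gamma$, now yields
\begin{equation}\label{pA}
\|\nabla p(t)\|_{C^\gamma}\le CA(t)^2 .
\end{equation}

Let $\xi(t)$ be the difference of the positions of two particles, and let $h=|\xi(0)|$. Then $|\xi|$ is comparable to $h$, $|\xi'|\le Ckh$ and $|\xi''|\le CA^2h^\gamma$. For $t\ge T/2$ and $0<\theta\le T/2$, Taylor's formula gives
\[
|\xi'(t)|\le\frac{Ch}\theta\int_{t-\theta}^tk\,ds+C\theta A(t)^2h^\gamma .
\]
Take $\theta=\var h^{(1-\gamma)/2}/A(t)$. Since $h$ is bounded and $k\in L^1(0,T)$, there is $A_\var$ such that $A(t)\ge A_\var$ implies $\theta\le T/2$ and $\int_{t-\theta}^tk\le\var^2$. In that case $|\xi'(t)|\le C\var A(t)h^\beta$. Fixing $\var$ small, we conclude that
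\[
[u(t)]_\beta\le\tfrac12A(t)\qquad\text{whenever }t\ge T/2\text{ and }A(t)\ge A_\var .
\]
Apply this at a time where the supremum in $A$ is attained. It gives $A\le\max\{2,A_\var,A(T/2)\}$. Hence
\begin{equation}\label{A2}
\sup_{t<T}\big(\|u\|_{C^{(1+\gamma)/2}}+\|\nabla p\|_{C^\gamma}\big)<\infty .
\end{equation}

\medskip
\emph{Step 5: the Taylor condition.}
It is assumed when $\omega\not\equiv0$, so let $\omega\equiv0$. Then $u$ is harmonic and $-\Delta p=\sum_{i,j}(\partial_ju_i)^2$. Thus $p\ge0$ and $a=|\nabla p|$ on $\Gamma_t$.

Suppose that $|\nabla p(t_j,z_j)|\to0$ with $z_j\in\Gamma_{t_j}$. Along a subsequence, $t_j\to t_\infty\in[0,T]$ and $z_j\to z_\infty\in\partial\Omega_{t_\infty}$. By Step 3 and \eqref{A2}, we may assume that $u(t_j)$, $p(t_j)$ and $\nabla p(t_j)$, composed with $X(t_j,\cdot)$, converge uniformly. We obtain a harmonic field $u_\infty$ and a function $p_\infty\in C^1(\overline{\Omega_{t_\infty}})$ with
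\[
p_\infty\ge0,\qquad -\Delta p_\infty=\sum_{i,j}(\partial_ju_{\infty,i})^2,\qquad p_\infty(z_\infty)=0,\qquad\nabla p_\infty(z_\infty)=0 .
\]
By \eqref{A1} and Lemma \ref{hopf}, $p_\infty\equiv0$. So $u_\infty$ is constant. This is impossible, because $\|u-\bar u\|_{L^2}$ is conserved and positive. Therefore $\inf a>0$.

\medskip
By Step 5, \eqref{B1}, \eqref{A1}, \eqref{B2} and \eqref{A2}, the hypotheses of Theorem \ref{thmIPTT} hold with $\var=\gamma/2$. The solution extends beyond $T$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
It suffices to consider $\sigma\ge0$. The reach of $\Gamma_t$ is at least $R(t)=\min\{1/\kappa(t),\delta(t)/2\}$, see \cite{reach}. This means that at each point of $\Gamma_t$ a ball of radius $R(t)$ touches the surface from either side. Hence $\Omega_t\in\cR_1(cR(t))$. If the upper limit in the theorem were finite, \eqref{geo} would hold with $\alpha=1$, and Theorem \ref{thm1} would extend the solution.
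\end{proof}

\section{Proof of Theorem \ref{thm3}}

By interpolation we may assume $q<\infty$. All constants below are independent of $t$.

\medskip
\emph{Step 1: the surface.}
The function $\eta$ solves
\[
\nabla\cdot\frac{\nabla\eta}{\sqrt{1+|\nabla\eta|^2}}=\mathcal H ,
\]
and this equation is uniformly elliptic by \eqref{ww}. Its derivatives $\partial_i\eta$ solve linear equations in divergence form with right side $\partial_i\mathcal H$. The De Giorgi--Nash estimate \cite[Theorem 8.24]{gt} bounds $\nabla\eta$ in a H\"older space. The local $W^{2,q}$ estimate \cite[Theorem 9.11]{gt} and Morrey's embedding then bound $\nabla\eta$ in $C^\alpha$, where $\alpha=1-(d-1)/q\in(\frac12,1)$. So $\Omega_t\in\cR_\alpha(r)$ for a fixed $r\in(0,1]$.

The energy $\|u\|_{L^2}^2+g\|\eta\|_{L^2}^2$ is conserved. Multiplying the curvature equation by $\eta$ gives $\|\nabla\eta\|_{L^2}^2\le C\|\eta\|_{L^2}\|\mathcal H\|_{L^2}$. Hence $\|\eta\|_{H^1}\le C$. Since the slope is bounded, we also have $\|\eta\|_{L^\infty}\le h_0$ for a constant $h_0$.

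\medskip
\emph{Step 2: the velocity.}
Let $Q=p+gx_d$, so that $\nabla Q=-\partial_tu-(u\cdot\nabla)u$. Put $\tilde\eta(x)=\eta(x')\chi(x_d-\eta(x'))$, where $\chi\in C_c^\infty(\R)$ and $\chi(0)=1$. Then $\|\nabla\tilde\eta\|_{L^2}\le C$, and $Q-g\tilde\eta$ vanishes on $\Gamma_t$. So $\nabla(Q-g\tilde\eta)$ is orthogonal to $\partial_tu$, which gives $\|\nabla Q\|_{L^2}\le C(1+[u]_1)$. Therefore
\[
\sup_x\|\nabla p\|_{L^2(\Omega_t\cap B(x,r))}\le C(1+[u]_1).
\]
Set
\[
K(t)=r^{-(d+2)/2}+\frac2T+\sup_{s\le t}\,[u(s)]_1 .
\]
For $t\ge T/2$, the hypotheses \eqref{hyp} hold on $[t-1/K(t),t]$ with a fixed $\cE$. As $\omega=0$, \eqref{lip} gives $[u(t)]_1\le K(t)/8+C$. Taking the supremum over earlier times, we conclude that $K$ is bounded. Then $\nabla_{x'}(u|_{\Gamma_t})$ is bounded, and by Lemma \ref{lemA} so is $\|\nabla p\|_{C^\alpha}$.

\medskip
\emph{Step 3: the Taylor condition.}
The function $Q$ is superharmonic, has finite Dirichlet integral, and is at least $-gh_0$ on $\Gamma_t$. By the weak maximum principle, $Q\ge-gh_0$. Thus
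\begin{equation}\label{deep}
p\ge g(-x_d-h_0).
\end{equation}
In the strip $\{-h_0-1<x_d<\eta\}$ the function $p$ is bounded and superharmonic, and it is nonnegative on the boundary. So $p\ge0$ in $\Omega_t$, and $a=|\nabla p|$ on $\Gamma_t$.

Suppose that $|\nabla p(t_j,z_j)|\to0$ with $z_j\in\Gamma_{t_j}$. Translate horizontally so that $z_j'=0$. By Steps 1 and 2, a subsequence of the surfaces and pressures converges locally in $C^1$. The limit is a nonnegative superharmonic function under a $C^{1,\alpha}$ graph. It vanishes together with its gradient at a boundary point, and by \eqref{deep} it is not identically zero. This contradicts Lemma \ref{hopf}. Hence $\inf a>0$.

We have verified \eqref{wzc}, and Theorem \ref{thmWZ} completes the proof. \qed

\appendix
\section{H\"older estimate for the pressure}

\begin{lem}\label{lemA}
Let $0<\alpha<1$ and $\Omega\in\cR_\alpha(1)$. Let $p\in C^2(\Omega)\cap C^1(\overline\Omega)$ vanish on $\partial\Omega$. Suppose that, for all $x\in\R^d$ and $0<\rho\le1$,
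\[
\int_{\Omega\cap B(x,\rho)}|\Delta p|\le A\rho^{d-1+\alpha},\qquad\|\nabla p\|_{L^2(\Omega\cap B(x,1))}\le A .
\]
Then $\|\nabla p\|_{L^\infty}+[\nabla p]_\alpha\le CA$, where $C$ depends only on $d$ and $\alpha$.
\end{lem}

\begin{proof}
Fix a unit ball $B$. Let $f=\Delta p$ in $\Omega\cap B$ and $f=0$ elsewhere. Let $F$ be the gradient of the Newtonian potential of $f$, so that $\nabla\cdot F=f$. Split the kernel into dyadic shells of radius $s$. For $|x-y|=h\le1$ we get
\[
|F(x)-F(y)|\le CA\sum_{s\le h}s^{\alpha}+CAh\sum_{s>h}s^{\alpha-1}\le CAh^\alpha .
\]
In the same way $|F|\le CA$. Thus $\Delta p=\nabla\cdot F$ in $\Omega\cap B$, with $\|F\|_{C^\alpha}\le CA$.

Let $B$ be centered on $\partial\Omega$. Poincar\'e's inequality bounds the $L^2$ norm of $p$ by $CA$ on a smaller concentric ball. The local boundedness and boundary $C^{1,\alpha}$ estimates \cite[Theorem 8.25 and Corollary 8.36]{gt} then bound $\|\nabla p\|_{C^\alpha}$ by $CA$ on a concentric ball of fixed radius. At a fixed distance from the boundary we subtract the local mean of $p$ and use the interior estimates \cite[Theorems 8.17 and 8.32]{gt}. These local bounds prove the lemma.
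\end{proof}

\section{Continuation theorems and the boundary point lemma}

The first statement is the continuation criterion of \cite{iptt}, specialized to smooth solutions. The condition $\Omega_t\in\cR_\var(r_0)$ gives both the uniform thickness of the domain and the uniform $C^{1,\var}$ bound on the surface required there.

\begin{thm}[Ifrim, Pineau, Tataru and Taylor]\label{thmIPTT}
Consider a smooth solution in case {\rm(D)} on $[0,T)$ with $\inf a>0$. Suppose that there are $\var,r_0>0$ such that $\Omega_t\in\cR_\var(r_0)$ for all $t<T$ and \eqref{ipttc} holds. Then the solution extends smoothly beyond $T$.
\end{thm}

\begin{thm}[Wang and Zhang \cite{wz}]\label{thmWZ}
A smooth solution in case {\rm(W)} on $[0,T)$ that satisfies \eqref{wzc} for some $q>2(d-1)$ extends smoothly beyond $T$.
\end{thm}

Finally, we use the Hopf--Oleinik lemma in the form valid for $C^{1,\var}$ boundaries. See the survey \cite{an}.

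\begin{lem}\label{hopf}
Let $D$ be a connected domain of class $C^{1,\var}$, $\var>0$. Let $P\in C^1(\overline D)$ be nonnegative and superharmonic in $D$. If $P(z)=0$ and $\nabla P(z)=0$ at some $z\in\partial D$, then $P\equiv0$.
\end{lem}

\end{document}
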